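\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}
\title[Simplicity of zeros of quadratic $L$-functions]
{On the simplicity of the zeros of quadratic Dirichlet $L$-functions over function fields}
\author{Claude}
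\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M38 (Primary); 11G20, 11R58 (Secondary)}
\keywords{Hyperelliptic ensemble, simple zeros, congruences of $L$-functions, R\'edei matrices}

\begin{abstract}
We prove that, over any fixed finite field of odd order, $100\%$ of the $L$-functions in the hyperelliptic ensemble have only simple zeros as the genus grows. It was known that about two thirds of the zeros are simple on average. As a consequence, almost all of the corresponding Jacobians have commutative endomorphism algebra. The proof is $2$-adic. It refines the congruence between the $L$-function and the product of the Euler factors at the ramified primes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Throughout, $q$ is a fixed power of an odd prime. For $n=2g+1$, the hyperelliptic ensemble $\mathcal{H}_n$ is the set of monic squarefree $D\in\F_q[T]$ of degree $n$. The $L$-function
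\[
L(u,\chi_D)=\prod_{j=1}^{2g}(1-\alpha_ju)
\]
is the numerator of the zeta function of the curve $C_D:Y^2=D(T)$. We call the $\alpha_j$ the \emph{eigenvalues} of $D$.

The zeros of Dirichlet $L$-functions over $\Q$ are expected to be simple; this is part of the Grand Simplicity Hypothesis \cite{RS}. Over $\F_q(T)$ there are exceptions \cite{Li}, and the problem is to show that they have density zero. In this article we solve this problem for \emph{every} fixed odd $q$.

If the prime factors of $D$ have degrees $d_1,\dots,d_r$, then $\chi_D$ is congruent modulo $2$ to the principal character of modulus $D$. Hence
\begin{equation}\label{eq:cong}
L(u,\chi_D)\equiv(1-u)^{-1}\prod_{i=1}^r(1-u^{d_i})\pmod 2 ;
\end{equation}
see \cite{Hall} for general congruences of this kind. As with $\lambda$-invariants in Iwasawa theory \cite{GV}, the number of zeros in each $2$-adic residue disc can thus be read off from the ramified Euler factors. This does not separate the zeros, since the disc around $1$ typically contains $\gg\log n$ of them. We lift \eqref{eq:cong} to a matrix and argue in two steps.
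\begin{quote}
The first correction term of the matrix shows that almost every $D$ has at most $(\log n)^{0.15}$ multiple eigenvalues. These are then Weil numbers of small degree, and so lie in a short list independent of $D$. The higher correction terms exclude each member of the list.
\end{quote}

The closest earlier results are the following.
\begin{itemize}
\item In \cite{Chav} and \cite{Kow}, irreducibility of the $L$-function and linear independence of its zeros are proved for most curves when $q$ is large in terms of $g$.
\item In \cite{BF}, pair correlation is used to show, for fixed $q$, that at least about two thirds of the zeros are simple on average over $\mathcal{H}_n$. This gives no lower bound for the proportion of $D$ all of whose zeros are simple.
\item In \cite{GL}, $4$-ranks of Picard groups are studied for fixed $q$ by means of R\'edei matrices.
\item In \cite{KPS}, non-vanishing at the central point is proved for $100\%$ of imaginary quadratic characters; see also \cite{Chowla}. A central zero has even order, so this is simplicity at one point.
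\end{itemize}

We use several known ideas. Our matrix is an arithmetic Alexander matrix, as in \cite{Mor}. The moment computation in \S\ref{subsec:moment} follows the method of unlinked indices of Heath-Brown \cite{HB} and Fouvry--Kl\"uners \cite{FK}. The principle behind \S\ref{sec:adic}, that alternating sums over a grid of primes are governed by Artin symbols, is due to Smith \cite{Smith}. We apply it to the matrix itself, and this allows us to replace his combinatorial arguments by the Cauchy--Schwarz inequality.

The plan is as follows.
\begin{enumerate}
\item The remainder of this section constructs the matrix.
\item In \S\ref{sec:main}, we state the main theorem and its applications.
\item In \S\ref{sec:primes}, we collect facts on the prime factors of a random $D$.
\item In \S\ref{sec:res}, we bound the number of multiple eigenvalues.
\item In \S\ref{sec:adic}, we show that a given Weil number is rarely a multiple eigenvalue.
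\item In \S\ref{sec:end}, we deduce the main theorem.
\end{enumerate}

\begin{notation}
We fix an embedding $\overline\Q\subset\overline\Q_2$ and normalize the valuation by $v(2)=1$. A vector over a local ring is \emph{primitive} if one of its coordinates is a unit. A \emph{pencil} is a square matrix whose entries are affine functions of one variable. It is \emph{regular} if its determinant is not identically zero. Implied constants may depend on $q$, and $n$ is large.
\end{notation}

\subsection{Marked primes}
Let $G$ and $\overline G$ be the absolute Galois groups of $\F_q(T)$ and $\overline\F_q(T)$. In a decomposition group at $\infty$, fix an arithmetic Frobenius $\Phi$ which fixes $\sqrt T$, and an element $\tau_\infty$ generating the maximal pro-$2$ quotient of inertia.

Let $P$ be a monic prime of degree $d$. A \emph{marking} of $P$ consists of a place of the separable closure above $P$, an element $\tau_P$ generating the maximal pro-$2$ quotient of its inertia group, and a Frobenius $\sigma_P$ at that place. The place determines a root $\theta_P$ of $P$. Put
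\[
\tau_{P,t}=\Phi^t\tau_P\Phi^{-t}\quad(0\le t<d),\qquad g_P=\Phi^d\sigma_P^{-1}\in\overline G .
\]

For a finite set $S$ of marked primes, let $G_S$ be the maximal pro-$2$ quotient of $\overline G$ unramified outside $S\cup\{\infty\}$. It is a free pro-$2$ group. By Kummer theory the $\tau_{P,t}$ with $P\in S$ form a basis. Let $\chi:G_S\to\{\pm1\}$ send each of them to $-1$. For $\alpha\in\overline\Z_2$ and $\omega\in\overline\Z_2^{\,S}$ there is a unique continuous function $\psi=\psi_{\alpha,\omega}$ on $G_S$ such that
\[
\psi(gh)=\psi(g)+\chi(g)\psi(h),\qquad \psi(\tau_{P,t})=\alpha^t\omega_P .
\]

\subsection{The Alexander matrix}
Let $D=P_1\cdots P_r\in\mathcal{H}_n$, with marked factors, and abbreviate the subscript $P_i$ to $i$. Define $X(z),M(z)\in\Mat_r(\Z_2[z])$ by
\begin{gather*}
(X(\alpha)\omega)_i=\psi_{\alpha,\omega}(g_i)+\tfrac12(\chi(g_i)-1)\,\omega_i,\\
M(z)=\diag(1-z^{d_i})+2X(z).
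\end{gather*}

\begin{prop}\label{prop:corank}
If $\alpha$ is a multiple eigenvalue of $D$, then $M(\alpha)$ has corank at least $2$.
\end{prop}
\begin{proof}
For a cocycle $\psi$ put $\psi^\Phi(g)=\psi(\Phi g\Phi^{-1})$. As $\chi$ is ramified at every puncture, $H^1(G_S,\Q_2(\chi))=H^1(C_{D,\overline\F_q},\Q_2)$. The map $\psi\mapsto\psi^\Phi$ induces the geometric Frobenius, which is semisimple by Weil's theorem. It fixes the coboundaries, and $\alpha\ne1$. So the cocycles with $\psi^\Phi=\alpha\psi$ form a space of dimension at least $2$. Up to scaling they are of the form $\psi=\psi_{\alpha,\omega}$.

In $G_S$ we have $\Phi^{d_i}\tau_i\Phi^{-d_i}=g_i\tau_i^{q^{d_i}}g_i^{-1}$. The value of $\psi$ on this element is $2\psi(g_i)+\chi(g_i)\omega_i$. Therefore
\begin{equation}\label{eq:eigen}
(\psi^\Phi-\alpha\psi)(\tau_{i,t})=
\begin{cases}0&\text{if }t<d_i-1,\\ (M(\alpha)\omega)_i&\text{if }t=d_i-1,\end{cases}
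\end{equation}
and the claim follows.
\end{proof}

For $k\ge1$ put $I_k=\{i:k\mid d_i\}$, $r_k=\#I_k$ and $c_i=d_i/k$. We call $i\in I_k$ \emph{odd} or \emph{even} according to the parity of $c_i$. We always write $k=2^\ell m$ with $m$ odd. In a pair $(k,\zeta)$, the letter $\zeta$ denotes an element of order $m$ in $\overline\F_2^\times$. Put
\begin{gather*}
F=\F_2(\zeta),\qquad F_0=\F_2(\zeta+\zeta^{-1}),\\
A_{k,\zeta}(y)=y\diag(c_i)+\bigl(X_{ij}(\zeta)\bigr)_{i,j\in I_k}.
\end{gather*}
Thus $A_{k,\zeta}$ is a pencil over $F$.

A $2$-adic unit $\alpha$ has \emph{type} $(k,\zeta,y)$ if $k$ is its order in $(\overline\Z_2/2)^\times$, and if $\zeta$ and $y$ are the images of $\alpha$ and $(1-\alpha^k)/2$ in $\overline\F_2$. Let $N_k(z)$ be obtained from $M(z)$ by dividing row $i$ by $2$ if $i\in I_k$, and by $1-z^{d_i}$ otherwise. If $\alpha$ has type $(k,\zeta,y)$, then $N_k(\alpha)$ is integral. Its reduction has the block form
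\begin{equation}\label{eq:block}
\begin{pmatrix}A_{k,\zeta}(y)&*\\0&1\end{pmatrix}.
\end{equation}
In particular, $A_{k,\zeta}(y)$ has corank at least $2$ if $\alpha$ is a multiple eigenvalue.

\section{Main results and applications}\label{sec:main}
\subsection{The main theorem}
\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, for every odd prime power $q$ and all odd $n\ge3$,
\[
\frac{\#\{D\in\mathcal{H}_n: L(u,\chi_D)\text{ has a multiple zero}\}}{\#\mathcal{H}_n}\ll_q(\log n)^{-c}.
\]
\end{thm}
\begin{proof}
This is deduced in \S\ref{sec:end} from Theorems \ref{thm:res} and \ref{thm:adic}.
\end{proof}

\begin{rem}
The theorem concerns simplicity only. We do not prove that the zeros are linearly independent, and we do not treat $D$ of even degree.
\end{rem}

\subsection{Applications}
\begin{cor}
The following statements hold for all $D\in\mathcal{H}_n$ outside a proportion $O((\log n)^{-c})$.
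\begin{enumerate}
\item The Jacobian of $C_D$ has no repeated isogeny factor over $\F_q$, and its algebra of $\F_q$-endomorphisms is commutative.
\item The M\"obius function of $C_D$ satisfies $\sum_{\deg\mathfrak a\le N}\mu(\mathfrak a)=O_D(q^{N/2})$ as $N\to\infty$, where $\mathfrak a$ runs over effective divisors.
\item $L(q^{-1/2},\chi_D)\ne0$.
\end{enumerate}
\end{cor}
\begin{proof}
Suppose that the zeros are simple. Then (1) follows from \cite[Theorem 2]{Tate}. For (2), expand $(1-u)(1-qu)/L(u,\chi_D)$ in partial fractions. Statement (3), which is the subject of \cite{KPS,Chowla}, holds because the central order of vanishing is even.
\end{proof}

\section{The prime factors of a random polynomial}\label{sec:primes}
\subsection{Degrees}
Put $\Lambda=\log n$ and $\kappa=\Lambda^{1/1000}$. An event holds \emph{with high probability} if it fails with probability $O(\Lambda^{-c})$ for an absolute $c>0$. A quantity is \emph{negligible} if it is $O(\exp(-\Lambda^9))$. A prime of degree $d$ is \emph{tiny} if $d\le\Lambda^{10}$ and \emph{large} otherwise. It is \emph{huge} if $d\ge e^{\sqrt\Lambda}$.

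Let $\K$ be the set of $k=2^\ell m$ such that $2^\ell\le\kappa$, and such that either $m\le\kappa$ or the order of $2$ modulo $m$ is at most $100\log\Lambda$. The divisor bound applied to the numbers $2^f-1$ gives $\#\K\le\kappa^2$. For $k\in\K$ we have $\#F\le2^\kappa$. At most $2^{f+1}$ elements $\zeta$ have $\#F_0=2^f$, so
\begin{equation}\label{eq:sumF}
\sum_{(k,\zeta),\ k\in\K}1/\#F_0\ll\kappa^2 .
\end{equation}
Call $k\in\K$ \emph{common} if $m\le\Lambda^{0.97}$, and \emph{rare} otherwise. Let $\K^+$ consist of the common integers and their doubles.

\begin{lem}\label{lem:degrees}
With high probability, a random $D\in\mathcal{H}_n$ has the following properties.
\begin{enumerate}
\item We have $r\le2\Lambda$, and at most $\kappa$ factors are tiny.
\item No integer $>\Lambda^3$ divides the degrees of two factors. No integer $>\kappa/2$ divides the degrees of two tiny factors.
\item For $k\in\K^+$, the set $I_k$ has at least $\Lambda/(10k)\ge\Lambda^{0.02}$ huge members of each parity, and at most $\Lambda^{0.6}/k$ members which are not huge.
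\item For $1<k\in\K\cup\K^+$, at least $\Lambda/10$ huge factors lie outside $I_k$.
\item For rare $k$, all members of $I_m$ are huge, and $\sum_{i\in I_m}2^{v(d_i)}\le\Lambda^{0.04}$.
\end{enumerate}
\end{lem}
\begin{proof}
At least half of all monic polynomials of degree $n$ are squarefree, so we may take $D$ uniform among all of them. The expected number of prime factors whose degree is at most $x$ and divisible by $k$ is at most $(1+\log x)/k$. The expected number of pairs of such factors is at most the square of this. The number of factors with degree in a given subset of $[1,n/2]$ has variance at most its mean, by pairwise independence.

Chebyshev's inequality gives the bound on $r$ and the lower bounds in (3) and (4). Markov's inequality gives the other statements. For the sum in (5), first discard the event that some term exceeds $\Lambda$; the remaining terms have total mean $O(\Lambda^{0.03}\log\Lambda)$. In (3)--(5) each $k$ fails with probability $O(\Lambda^{-0.009})$, and there are $O(\kappa^2)$ values of $k$.
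\end{proof}

From now on we condition on degrees $d_1,\dots,d_r$ as in Lemma \ref{lem:degrees}, and on the tiny factors with their markings. A \emph{random marked prime} of degree $d$ is a uniformly chosen prime of degree $d$, with a fixed marking conjugated by a Haar-random element of $G$. The large factors of $D$ may be taken to be independent random marked primes. They fail to be distinct with negligible probability, and we set all functions of $D$ equal to zero in that event.

\subsection{Equidistribution}
\begin{lem}\label{lem:cheb}
Let $H$ be a finite $2$-group which is a quotient of $\overline G$ ramified at $O(n)$ points, and let $f:H\to\mathbb{C}$ satisfy $|f|\le1$. For a random marked prime $P$ of degree $d$,
\[
\E f(g_P)=\frac1{\#H}\sum_{h\in H}f(h)+O(\#H\cdot nq^{-d/2}).
\]
\end{lem}
\begin{proof}
By Fourier inversion it suffices to show that $\|\E\rho(g_P)\|\ll nq^{-d/2}$ for each non-trivial irreducible unitary representation $\rho$ of $H$. Conjugating the marking by $h\in\overline G$ replaces $g_P$ by $(\Phi^dh\Phi^{-d})g_Ph^{-1}$. By Schur's lemma, the average over $h$ vanishes unless $\rho$ is isomorphic to its conjugate by $\Phi^d$.

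In that case $\rho$ extends to an Artin representation $\tilde\rho$ over $\F_{q^d}(T)$, and the average is
\[
\tilde\rho(\Phi^d)\,\operatorname{tr}\tilde\rho(\sigma_P^{-1})/\dim\rho .
\]
Here $\sigma_P$ is a Frobenius at $T=\theta_P$, and $\theta_P$ is uniform among the elements of degree $d$ over $\F_q$. The representation $\tilde\rho$ is tame and has no geometric invariants. Weil's bound now gives the result.
\end{proof}

\subsection{Quadratic symbols}
Let $k\le\Lambda^3$. For $j\in I_k$ and $t\in\Z/k$, let $\pp_{j,t}$ be the minimal polynomial of $\theta_j^{q^t}$ over $\F_{q^k}$. For $i\in I_k$, let $l_{ij}(t)\in\F_2$ describe the action of $g_i$ on $\sqrt{\pp_{j,t}}$. When $k=1$ we write $e_{ij}$ for this symbol. Modulo $2$, cocycles are homomorphisms. So if $i\in I_k$ and $\omega$ is supported on $I_k$, then modulo $(2,z^k-1)$
\begin{equation}\label{eq:redei}
(X(z)\omega)_i\equiv\sum_{j\in I_k}\sum_{t\in\Z/k}l_{ij}(t)(z^t\omega_j+\omega_i)+\sum_{j\notin I_k}e_{ij}\omega_i .
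\end{equation}

\begin{lem}\label{lem:symbols}
Let $i,j\in I_k$, and put $\epsilon=(q^k-1)/2\bmod2$.
\begin{enumerate}
\item We have $l_{ij}(t)+l_{ji}(-t)=\epsilon c_ic_j$ unless $i=j$ and $t=0$.
\item Let $P_i$ be large and fix the other factors. Then the $l_{ij'}(t)$ with $j'\in I_k\setminus\{i\}$ and the $e_{ij'}$ with $j'\notin I_k$ are jointly uniform, up to an error $O(q^{-\Lambda^{10}/5})$.
\item Let $P_i$ and $P_j$ be large, with $i\neq j$, and let $0\ne\gamma\in\F_2^{\Z/k}$. For functions $f,f'$ of a marked prime which are bounded by $1$,
\[
\E\, f(P_i)f'(P_j)(-1)^{\sum_t\gamma_tl_{ij}(t)}\ll q^{-\Lambda^{10}/5}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Since $\pp_{j,t}$ is monic, $\Phi^k$ fixes its square root. Hence $(-1)^{l_{ij}(t)}$ is the Legendre symbol of $\pp_{j,t}$ modulo $\pp_{i,0}$, and (1) is quadratic reciprocity over $\F_{q^k}$. Statement (2) is Lemma \ref{lem:cheb} for an elementary abelian group of order at most $2^{rk}$. For (3), apply Cauchy--Schwarz in $P_i$, and then Lemma \ref{lem:cheb} to each pair of distinct values of $P_j$.
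\end{proof}

\section{The residual side}\label{sec:res}
\subsection{Eigenvalues of large order}
\begin{lem}\label{lem:hyper}
Let $E$ be an algebraically closed field, $\rho\in(E^\times)^t$ a row vector, and $\Delta(y)$ a diagonal $t\times t$ pencil over $E$. Let $Y$ be a variable $t\times t$ matrix with zero diagonal. There is a non-zero polynomial $f(Y)$ over $E$, of degree at most $2t^2$, which vanishes whenever the equations
\[
(\Delta(y)+Y)\omega=0,\qquad\rho\omega=0
\]
have a solution $(y,\omega)$ with $\omega\ne0$ in an extension of $E$.
\end{lem}
\begin{proof}
We may assume $t\ge2$. The pairs $(y,[\omega])$ with $\rho\omega=0$ form a variety of dimension $t-1$. Each such $\omega$ has two non-zero coordinates, so it imposes $t$ independent affine conditions on $Y$. Hence there is no solution for generic $Y$.

It follows that two suitable $E$-linear combinations of the maximal minors of the system are coprime in $E(Y)[y]$. Take their resultant. If one of them is non-zero and free of $y$, take that one instead.
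\end{proof}

The next lemma is a form of a theorem of Oesterl\'e \cite{Oes}.

\begin{lem}\label{lem:oes}
Let $\mathfrak o$ be a complete discrete valuation ring with uniformizer $\varpi$ and finite residue field $F_0$. Let $f\ne0$ be a polynomial in $N$ variables over an algebraic closure of its fraction field. Let $a$ be uniform in a coset of $\varpi\mathfrak o^N$ in $\mathfrak o^N$. The probability that $f$ has a zero congruent to $a$ modulo $\varpi^\nu$, in some valued extension, is at most $(\#F_0)^{1-\nu}\deg f$.
\end{lem}
\begin{proof}
Scale $f(a+\varpi^jY)$ to have Gauss norm one. Let $f_j$ be its reduction and $\delta_j=\deg f_j$. Then $\delta_j$ depends only on $a\bmod\varpi^j$, and a zero as in the statement forces $\delta_\nu\ge1$. By Taylor expansion, $\delta_{j+1}(a+\varpi^jb)$ is at most the multiplicity of $f_j$ at the reduction of $b$. The average multiplicity of $f_j$ on $F_0^N$ is at most $\delta_j/\#F_0$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. Thus $\E\delta_\nu\le(\#F_0)^{1-\nu}\deg f$.
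\end{proof}

\begin{prop}\label{prop:large}
Fix $(k,\zeta)$ with $k>\kappa/2$ and $r_k\ge2$. The following bounds hold up to negligible errors.
\begin{enumerate}
\item If $\zeta\ne1$, the probability that $A_{k,\zeta}(y)$ has corank at least $2$ for some $y\in\overline\F_2$ is $O(r_k^2/\#F_0)$.
\item Let $\ell\ge8$ and $\nu=2^{\ell-8}$. The probability that some multiple eigenvalue reduces to $\zeta$ and has order $k$ modulo $2^{3/4}$ is $O(r_k^22^{-\nu})$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $i_0\in I_k$ have least degree, and put $I=I_k\setminus\{i_0\}$. By Lemma \ref{lem:degrees}(2), $k\le\Lambda^3$ and all members of $I$ are large. Fix $P_{i_0}$. By Lemma \ref{lem:symbols}(3), the symbols $l_{ij}(t)$ with $i<j$ in $I$ are uniform and independent of all the symbols which do not involve two distinct members of $I$, up to a negligible error. Condition on the latter symbols, and on the sums $\sum_tl_{ij}(t)$. By \eqref{eq:redei}, this fixes the diagonal of $X$ on $I$ and the row $\rho=(X_{i_0j})_{j\in I}$ modulo $(2,z^k-1)$. We choose representatives for them in $\F_2[z]$.

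Put $s=z+z^{-1}$. Let $\mathfrak o$ be the completion of $\F_2[s]$ at the prime $\qq$ below $z=\zeta$; its residue field is $F_0$. For $i<j$ in $I$, reciprocity lets us write
\[
X_{ij}=a_{ij}+zb_{ij},\qquad X_{ji}=a_{ij}+z^{-1}b_{ij}+(\text{a fixed term}),
\]
with $a_{ij},b_{ij}\in\F_2[s]$. This change of variables has determinant $s$, which is a unit if $\zeta\ne1$ and a uniformizer if $\zeta=1$. If $\zeta\ne1$, the point $(a_{ij},b_{ij})_{i<j}$ is uniform modulo $\qq^{2^\ell}$. If $\zeta=1$, it is uniform modulo $\qq^{2^{\ell-1}}$ given its class modulo $\qq$. Before the conditioning, each $\rho_j$ is uniform by Lemma \ref{lem:symbols}(1) and (2).

(1) Outside an event of probability $O(r_k/\#F_0)$, no $\rho_j(\zeta)$ vanishes. If the corank is at least $2$, there is a null vector $\omega\ne0$ with $\omega_{i_0}=0$. Apply Lemma \ref{lem:hyper} and the Schwartz--Zippel lemma.

(2) Outside an event of probability $O(r_k2^{-\nu})$, no $\rho_j$ is divisible by $\qq^\nu$. Let $\alpha$ be an eigenvalue as in the statement. Choose a primitive $\omega$ with $M(\alpha)\omega=0$ and $\omega_{i_0}=0$. Put $y=(1-\alpha^k)/2$, so that $v(y)\ge-\frac14$, and put $\lambda=\frac14+\max(0,-v(y))$.

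For $i\notin I_k$ we have $v(1-\alpha^{d_i})\le v(1-\alpha^{k/2})$. This is less than $\frac34$, and less than $\frac12$ if $v(y)<0$. Hence $v(\omega_i)\ge\lambda$ for such $i$. For $i\in I_k$ we have $(1-\alpha^{d_i})/2\equiv\bar c_iy$ modulo $2^{1/2}$, where $\bar c_i\in\{0,1\}$ is the parity of $c_i$. So the restriction of $\omega$ to $I$ is primitive, and both
\begin{equation}\label{eq:approx}
\bigl(y\diag(\bar c_i)+X(\alpha)|_{I\times I}\bigr)\omega\quad\text{and}\quad\rho(\alpha)\omega
\end{equation}
have valuation at least $\lambda$.

The valuation ring of the tilt $\mathbb{C}_2^\flat$ has characteristic $2$. It maps onto $\overline\Z_2/2$, preserving valuations less than $1$. Lift $\alpha$, $y$ and $\omega$ to $\mathbb{C}_2^\flat$. When $v(y)<0$, do this by lifting $y^{-1}$ and, for odd $i$, the integral elements $y\omega_i$. Then \eqref{eq:approx} persists. Sending $z$ to the lift of $\alpha$ embeds $\mathfrak o$ in $\mathbb{C}_2^\flat$. Since $v(1-\alpha^{k/2})<\frac34$, we have $v(\qq)<2^{2-\ell}$, and so $v(\qq^{16\nu})<\frac14$.

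Change one coordinate of $\omega$ so that $\rho\omega=0$. The first vector in \eqref{eq:approx} is then still divisible by $\qq^{15\nu}$. Moreover $\omega$ has two coordinates not divisible by $\qq^\nu$. We can therefore make that vector zero by changing one off-diagonal entry in each row by a multiple of $\qq^{14\nu}$. Thus $(a_{ij},b_{ij})$ is congruent modulo $\qq^\nu$ to a zero of the polynomial of Lemma \ref{lem:hyper}. That polynomial depends only on the conditioned data, so Lemma \ref{lem:oes} applies.
\end{proof}

\subsection{A first moment}\label{subsec:moment}
In this subsection $k\in\K^+$ and $A=A_{k,\zeta}$.

\begin{lem}\label{lem:support}
With probability $1-O(\Lambda^{-10})$, the following holds for all $y\in\overline\F_2$. No non-zero left or right null vector of $A(y)$ vanishes at all huge indices. If $k=1$, a right null vector which is constant on the huge indices is constant.
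\end{lem}
\begin{proof}
Consider the block of $A$ whose rows are huge and even and whose columns are not huge. It is independent of $y$, and it is uniform over $F$ up to a negligible error. By Lemma \ref{lem:degrees}(3), its columns are independent with the stated probability. The same holds for the rows of the opposite block. This proves the first claim. If $k=1$, the even rows kill constant vectors by \eqref{eq:redei}, and the second claim follows.
\end{proof}

\begin{prop}\label{prop:moment}
Let $R\supset F$ be a field with $2^h$ elements, where $h\le2\kappa^2$, and let $F(y)=R$. Kernels are taken over $R$, and $\Tr=\Tr_{R/\F_2}$.
\begin{enumerate}
\item We have $\E\,\#\ker A(y)\ll1$, except for at most $2^{h/2}$ exceptional values of $y$. For those, $\E\,\#\ker A(y)\ll2^h$. Exceptional values occur only if $k=1$ or $F\ne F_0$.
\item For $b\ne b'$ in $I_k$, let $A^{bb'}$ be obtained by replacing rows $b,b'$ by their sum, and likewise the columns. If $y\notin\F_2$ is not exceptional, then $\E\,\#\ker A^{bb'}(y)\ll1$.
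\item Let $k=1$. With probability $1-O(\Lambda^{-10})$, every left null vector $\eta$ for which $(\Tr\eta_i)_i$ is not constant has the following property: the average of $(-1)^{\Tr\eta_i}$ over huge $i$ is at most $\Lambda^{-0.2}$ in absolute value.
\end{enumerate}
\end{prop}
\begin{proof}
By orthogonality,
\begin{equation}\label{eq:fourier}
\E\,\#\ker A(y)=2^{-hr_k}\sum_{\omega,\eta\in R^{I_k}}\E(-1)^{\Tr\eta^{\mathsf t}A(y)\omega}.
\end{equation}
Put $w_i=(\omega_i,\eta_i)\in R^2$ for $i\in I_k$, and $w_i=0$ otherwise. Give $R^2$ the quadratic form $Q(\omega,\eta)=\Tr\eta\omega$, with polar form $B$. Let $\zeta$ act on $R^2$ by the isometry $(\omega,\eta)\mapsto(\zeta\omega,\zeta^{-1}\eta)$.

Insert \eqref{eq:redei} in \eqref{eq:fourier}, and use reciprocity to eliminate one symbol from each pair $l_{ij}(t),l_{ji}(-t)$. The remaining symbol has coefficient $Q(w_i+\zeta^tw_j)$. The symbols $l_{ii}(t)$ with $2t=0$ have coefficient zero. For $j\notin I_k$, the coefficient of $e_{ij}$ is $Q(w_i+w_j)$. Say that $i$ and $j$, possibly equal, are \emph{linked} if $Q(w_i+\zeta^tw_j)\ne0$ for some $t$.

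\emph{Reduction to maximal subspaces.} Let $\mathcal S$ be the set of large indices not linked to themselves. By Lemma \ref{lem:symbols}, we may discard the terms in which two distinct large indices are linked, or in which a member of $\mathcal S$ is linked to some index. Their total is negligible.

In a remaining term, at most $h$ large indices lie outside $\mathcal S$. Indeed, there are none if $\zeta=1$. If $\zeta\ne1$, some large index lies outside $I_k$, which forces $Q(w_i)=0$ for all $i$. The large indices linked to themselves then give mutually orthogonal hyperbolic pairs $w_i,\zeta^tw_i$.

The points $\zeta^tw_i$ with $i\in\mathcal S$ span a $\zeta$-stable affine $\F_2$-subspace $w_*+U$ with $Q|_U=0$. Every $w_j$ lies in $w_*+U^\perp$. If $\dim U=h-\delta$, the indices in $\mathcal S$ have at most $2^{h-\delta}$ possible values and the others at most $2^{h+\delta}$. So the terms with $\delta\ge1$ contribute at most
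\[
2^{O(h^2)}(r_k+1)^h2^{-(r_k-2h-2\kappa)}\le2^{-r_k/2}
\]
in absolute value. When $\delta=0$, all $w_i$ lie in $w_*+U$. Up to errors of the same size, \eqref{eq:fourier} is therefore a sum over the $\zeta$-stable cosets $w_*+U$ with $Q|_U=0$ and $\dim U=h$. The summand is the average of the sign as the $w_i$, $i\in I_k$, range independently over the coset. If $k>1$, only cosets containing $0$ occur. The sign no longer depends on the primes.

\emph{The case $k>1$.} If $\epsilon=1$, then $k$ is odd and $\zeta\ne1$. The reciprocity terms with $i\ne j$ then vanish on summing over $t$. So the exponent of $-1$ is
\[
\sum_{i\text{ odd}}\Tr\bigl((y+a)\eta_i\omega_i\bigr),\qquad a=\epsilon\sum_{0<t<k/2}(1+\zeta^{-t}).
\]
The polar form of each summand is $B((y+a)w,w')$, where $y+a$ acts as a scalar. A quadratic function with non-zero polar form has bias at most $\frac12$. So the subspaces $U$ not stable under $y+a$ contribute $o(1)$ in total.

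Under the two operators $\zeta$ and $y+a$, the space $R^2$ is the sum of two simple modules, namely the axes. If they are not isomorphic, $U$ is an axis. If $\zeta=1$, then $U$ is an $R$-line, and $Q|_U=0$ again forces it to be an axis. In the remaining case the involution of $R$ inverts $\zeta\neq1$ and fixes $y+a$. This defines the exceptional $y$, and there are then at most $2^h+1$ choices of $U$.

\emph{The case $k=1$.} We may assume $y\notin\F_2$, since otherwise there are $O(1)$ cosets. Write $w_i=w_*+u_i$. The form $\beta((\omega,\eta),(\omega',\eta'))=\Tr\eta'\omega$ is alternating on $U$. Let $Q_\beta$ be a quadratic form on $U$ with polar form $\beta$, equal to zero if $\beta=0$. The exponent is
\[
\sum_i\Tr y\eta_i\omega_i+\epsilon\sum_{i<j}\Tr\eta_j(\omega_i+\omega_j),
\]
where $i,j$ run over the odd indices. Their number is odd because $n$ is odd. Hence the exponent equals
\[
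\sum_i\bigl(\Tr y\eta_i\omega_i+\epsilon Q_\beta(u_i)\bigr)+\epsilon Q_\beta\Bigl(\sum_iu_i\Bigr).
\]
Expand the sign of the last term in characters of $U$. As before, we may restrict to those $U$ which are stable under $(\omega,\eta)\mapsto((y+\epsilon)\omega,y\eta)$. For them, each summand of the first sum is affine in $u_i$.

If $U$ is an axis, then $\beta=0$, and the average vanishes unless $w_*\in U$. Otherwise $U=\{(\omega,\gamma\omega^\sigma)\}$, where $\gamma\ne0$ and $\sigma$ is an automorphism of $R$ with $y^\sigma=y+\epsilon$. The condition $Q|_U=0$ forces $\sigma$ to have order $2$ and to fix $\gamma$. This defines the exceptional $y$. The form $\beta$ is then non-degenerate, so the average has absolute value $2^{-h/2}$. There are at most $2^{h/2}$ such subspaces, each with $2^h$ cosets. This proves (1).

For (2), restrict \eqref{eq:fourier} to $w_b=w_{b'}$ and multiply by $2^h$. The same argument, with the averages taken over the other indices, leaves only the two axes.

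For (3), sum in \eqref{eq:fourier} only over those $\eta$ which violate the conclusion, and take absolute values. This bounds the expected number of such left null vectors. On each of the $2^{O(h^2)}$ cosets, the function $\Tr\eta$ is either constant or balanced. Cosets of the first kind contribute nothing. Each of the others contributes $O(\exp(-\Lambda^{0.5}))$ by Hoeffding's inequality.
\end{proof}

\subsection{Counting multiple eigenvalues}
Now let $k$ be common and $A=A_{k,\zeta}$. Dividing the odd rows of $A$ by $y$ gives a pencil $A^\infty$ in the variable $1/y$. At the point $y=\infty$ we use $A^\infty$ in place of $A$, and we put $F(\infty)=F$. The corank there is that of $A_{2k,\zeta}(0)$. If $A$ is regular, let $\delta_{k,\zeta}$ be the sum over $y\in\mathbb{P}^1(\overline\F_2)$ of the least order of vanishing of a cofactor at $y$.

\begin{prop}\label{prop:second}
There is an event $\mathcal G_{k,\zeta}$ of probability $1-O(\Lambda^{-10})$ on which $A$ is regular, and on which the second largest exponent $e$ of an elementary divisor at any $y\in\mathbb{P}^1(\overline\F_2)$ satisfies $\#F(y)^e<2^{\kappa^2}$. Moreover,
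\[
\E\bigl(\delta_{k,\zeta}1_{\mathcal G_{k,\zeta}}\bigr)\ll\kappa^2/\#F_0 .
\]
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:moment} at a non-exceptional $y$ with $h\ge\kappa^2$. It shows that $A$ and all $A^{bb'}$ are regular with the required probability. We also assume the conclusion of Lemma \ref{lem:support} for $k$ and $2k$.

Suppose that the bound on $e$ fails at a closed point $\pp$ of $\mathbb{P}^1_F$. Let $R$ be the quotient of its local ring by $\pp^e$, so that $\#R\ge2^{\kappa^2}$. The left and right kernels over $R$ contain free direct summands of $R^{I_k}$ of rank $2$. By Lemma \ref{lem:support}, there are a left null vector $\eta$ and huge indices $b,b'$ such that $\eta_b-\eta_{b'}$ is a unit. If $\pp=\infty$ we can take $b,b'$ even.

Some primitive right null vector has $\omega_b=\omega_{b'}$, so $A^{bb'}$ has a primitive null vector over $R$. Conversely, view any null vector $\omega$ of $A^{bb'}$ as a vector with $\omega_b=\omega_{b'}$. Then $A\omega$ is supported on $\{b,b'\}$, with equal coordinates there. Pairing with $\eta$ gives $A\omega=0$.

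The coordinates of a primitive null vector $\omega$ over $R$ of a regular pencil $C(y)=C_0+yC_1$ span $R$ over $F$. Indeed, after extending scalars, choose $y_0$ with $C(y_0)$ invertible. Then $C(y_0)^{-1}C_1\omega=(y_0-y)^{-1}\omega$. So the span is an ideal, and it contains a unit.

Now fix $b,b'$. Condition on the other primes and on the sums $l_{bj}(t)+l_{b'j}(t)$ for $j\in I_k\setminus\{b,b'\}$. These data determine $A^{bb'}$, except for the constant term of one diagonal entry. There are thus at most $r\,\#F$ possible triples consisting of a regular $A^{bb'}$ and a pair $(\pp,e)$ as above. For each triple choose one primitive null vector $\omega$. By \eqref{eq:redei}, the equation $(A\omega)_b=0$ prescribes the class of
\[
\sum_{j\ne b,b'}\sum_tl_{bj}(t)\zeta^t\omega_j\quad\text{in }R/F\omega_b .
\]
This class is uniform, up to a negligible error. So the total probability of failure is $O(r^3(\#F)^22^{-\kappa^2})$, which proves the first claim.

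On the resulting event, a point of corank $c\geq2$ contributes at most $\kappa^2(c-1)$ to $\delta_{k,\zeta}$. We have $c-1\le\#F(y)^{c-2}$. Summing the bounds of Proposition \ref{prop:moment}(1), divided by $\#F(y)^2$, gives the second claim. For $y=\infty$ we apply that proposition to $2k$.
\end{proof}

\begin{lem}\label{lem:count}
On $\mathcal G_{k,\zeta}\cap\mathcal G_{k/2,\zeta}$, at most $2^\ell(\delta_{k,\zeta}+\delta_{k/2,\zeta})$ distinct multiple eigenvalues have a type of the form $(k,\zeta,y)$. The terms involving $k/2$ are omitted if $\ell=0$.
\end{lem}
\begin{proof}
Write $z=[\zeta](1+x)$, where $[\zeta]$ is the Teichm\"uller lift. The eigenvalues in question lie in the region $2^{-\ell}\le v(x)<2^{1-\ell}$, with no upper bound if $\ell=0$. Let $\Gamma$ be a $\overline\Z_2$-linear combination of the cofactors of $N_k(z)$ indexed by $I_k\times I_k$, whose coefficients have sufficiently general reductions. It has no pole in this region, and it vanishes at the multiple eigenvalues there.

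Substitute $x=2^{2^{-\ell}}\xi$ and reduce $\Gamma$ as a rational function of $\xi$. By the computation giving \eqref{eq:block}, we obtain a general combination of the cofactors of $A_{k,\zeta}(\xi^{2^\ell})$. This bounds the number of multiple eigenvalues in each residue class $\xi\ne0$, and also in the class $\xi=0$ if $\ell=0$.

If $\ell\ge1$, substitute instead $x=2^{2^{1-\ell}}\xi$. We obtain a general combination of the cofactors of $A^\infty_{k/2,\zeta}$ with even row and column indices, at $y=\xi^{2^{\ell-1}}$. At $\infty$ these generate the ideal of all cofactors, since the odd block is invertible there. By the theory of Newton polygons, the number of zeros of $\Gamma$ in the open annulus is the order of the first reduction at $0$ plus the order of the second at $\infty$. The bound follows.
\end{proof}

\subsection{Summary}
In the following definition, null vectors of $A_{k,\zeta}(y)$ are taken over $\overline\F_2$ and extended by zero outside $I_k$. If $k=1$, a vector $\omega$ is \emph{restricted} when $\sum d_i\omega_i=0$. If $k>1$, all vectors are restricted.

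\begin{defn}\label{def:adm}
The matrix $A_{k,\zeta}(y)$ is \emph{admissible} if:
\begin{enumerate}
\item its corank is at most $\Lambda^{0.15}$;
\item no non-zero left null vector vanishes at all huge indices;
\item no non-zero restricted right null vector is constant on the huge indices;
\item there are at least $\Lambda^{1/2}$ huge indices at which all restricted left null vectors vanish.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:res}
With high probability, $D$ has at most $\Lambda^{0.15}$ distinct multiple eigenvalues, and $A_{k,\zeta}(y)$ is admissible whenever $(k,\zeta,y)$ is the type of one of them.
\end{thm}
\begin{proof}
The type of a multiple eigenvalue has $r_k\ge2$, hence $k\le\Lambda^3$. This leaves at most $\Lambda^6$ pairs $(k,\zeta)$. The order of the eigenvalue modulo $2^{3/4}$ is $k$ or $k/2$, so Proposition \ref{prop:large}(2) excludes $2^\ell>\kappa$. Any other $k\notin\K$ has $m>\kappa$ and $\#F_0\ge2^{50\log\Lambda}$, and it is excluded by Proposition \ref{prop:large}(1).

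Let $k$ be rare. By \eqref{eq:cong} and Lemma \ref{lem:degrees}(5), at most $\Lambda^{0.04}$ eigenvalues reduce to $\zeta$, and $r_k\le\Lambda^{0.04}$. By Proposition \ref{prop:large}(1) and \eqref{eq:sumF}, the expected number of multiple eigenvalues with rare $k$ is $O(\kappa^2\Lambda^{0.12})$. Admissibility follows from Lemma \ref{lem:degrees}(4) and (5).

With high probability, the event $\mathcal G_{k,\zeta}$ and the conclusion of Lemma \ref{lem:support} hold for all common $k$ and all $\zeta$. On this event $\sum2^\ell\delta_{k,\zeta}$ has mean $O(\kappa^5)$. Markov's inequality and Lemma \ref{lem:count} give the bound on the number of multiple eigenvalues, as well as condition (1). Lemmas \ref{lem:support} and \ref{lem:degrees}(4) give (2) and (3), and also (4) if $k>1$. For (3) with $k=1$, note that a non-zero constant vector is not restricted, since $n$ is odd.

It remains to prove (4) for $k=1$. By Proposition \ref{prop:moment}(1), the probability that some $y$ of degree $h<\kappa^2$ has corank at least $2$ and $\#\ker A(y)>\Lambda^{0.1}$ is
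\[
\ll\sum_h\frac{2^{3h/2}}{\max(\Lambda^{0.1},2^{2h})}\ll\Lambda^{-0.025}.
\]
Exclude this event, and assume Proposition \ref{prop:moment}(3) for all $y$ with $\#\F_2(y)\le\Lambda^{0.1}$. For $y$ of corank at least $2$, let $W$ be the space of vectors $(\Tr\eta_i)_i$, where $\eta$ runs over the restricted left null vectors over $\F_2(y)$. Then $\#W\le\Lambda^{0.1}$, and $W$ contains no non-zero constant vector. By orthogonality, $W$ vanishes on a proportion at least $\Lambda^{-0.1}-\Lambda^{-0.2}$ of the huge indices. This gives (4).
\end{proof}

\section{The $2$-adic side}\label{sec:adic}
Fix an algebraic integer $\alpha$ of degree at most $\Lambda^{0.15}$ whose conjugates all have absolute value $\sqrt q$. Let $(k,\zeta,y)$ be its type. Let $\Oc$ be the ring of integers of $\Q_2(\alpha)$, with residue field $\F$. Write $X=X(\alpha)$ and $N=N_k(\alpha)$.

\begin{thm}\label{thm:adic}
The probability that $\alpha$ is a multiple eigenvalue and $A_{k,\zeta}(y)$ is admissible is $O(\exp(-\Lambda^{0.4}/5))$.
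\end{thm}

\subsection{Alternating sums}
Consider a family of sets $S_x$ of marked primes, indexed by $x\in\{0,1\}^d$. Suppose that whether a given prime belongs to $S_x$ depends on at most one coordinate of $x$. Assign a value $\omega_P\in\Oc$ to each prime which occurs. Let $\chi_x$ and $\psi_x$ be the resulting functions $\chi$ and $\psi_{\alpha,\omega}$ for $S_x$, viewed on $\overline G$. Write $\sum^\pm$ for the sum over $x$ with sign $(-1)^{x_1+\dots+x_d}$.

\begin{lem}\label{lem:diff}
We have $\sum^\pm\chi_x\equiv0\pmod{2^d}$ and $\sum^\pm\psi_x\equiv0\pmod{2^{d-1}}$.
\end{lem}
\begin{proof}
Let $S$ be the union of the $S_x$. By continuity it suffices to evaluate on a word $g$ in the basis of $G_S$. Then $\chi_x(g)$ is a product of $d$ signs, each depending on one coordinate. Its alternating sum is thus a product of $d$ even integers.

By the cocycle rule, $\psi_x(g)$ is a sum of terms $\pm\chi_x(g')\psi_x(\tau)$, where $\tau$ is a basis element. The factor $\psi_x(\tau)$ depends on at most one coordinate. Each of the other coordinates contributes an even factor.
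\end{proof}

\begin{prop}\label{prop:bias}
Let $1\le j\le\Lambda^{0.4}$ and $\eta,\omega\in\F^r$. Suppose that there is a set $V$ of $j+1$ huge indices on which $\eta$ vanishes and $\omega$ is not constant. Suppose also that $\eta_b\ne0$ for some huge $b$. Then there is an additive map $\vartheta:\F\to\F_2$ with the following property. If $\Xi$ is an additive character of $\Mat_r(\Oc/2^{j+1})$ such that
\[
\Xi(2^jY)=(-1)^{\vartheta(\eta^{\mathsf t}Y\omega)}\quad\text{for all }Y,
\]
then $|\E\,\Xi(X)|\le\exp(-e^{\sqrt\Lambda/2})$.
\end{prop}
\begin{proof}
Choose $a,s\in V$ with $\omega_a\ne\omega_s$, and choose $\vartheta$ with $\vartheta(\eta_b(\omega_a-\omega_s))=1$. Lift $\omega$ to $\Oc^r$. Fix the marked primes outside $V\cup\{b\}$, and apply Cauchy--Schwarz once in each of the other $j+2$ variables. This gives
\[
|\E\,\Xi(X)|^{2^{j+2}}\le\E\,\Xi\Bigl(\sum\nolimits^{\pm}X_x\Bigr).
\]
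Here each index in $V\cup\{b\}$ carries two independent marked primes, and $x$ runs over the ways of selecting one at each index. Coincidences among these primes have probability $O(n^2q^{-e^{\sqrt\Lambda}})$ and may be ignored.

By Lemma \ref{lem:diff}, the rows of $\sum^\pm X_x$ indexed by $V\cup\{b\}$ are divisible by $2^j$. The other rows are divisible by $2^{j+1}$. Since $\eta$ vanishes on $V$, only row $b$ contributes to the value of $\Xi$.

For $x\in\{0,1\}^V$, form $\chi_x$ and $\psi_x$ from the selected primes and the vector $\omega$, \emph{omitting} the prime of index $b$. Put
\[
f(g)=\vartheta\Bigl(\eta_b\,2^{-j}\sum\nolimits^\pm\bigl(\psi_x(g)+\tfrac12(\chi_x(g)-1)\omega_b\bigr)\Bigr)\in\F_2 .
\]
Including a prime of index $b$ would not change this alternating sum modulo $2^{j+1}$. This follows from Lemma \ref{lem:diff}, with the presence of that prime as an extra coordinate. If $P,P'$ are the two primes of index $b$, we conclude that
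\[
\Xi\Bigl(\sum\nolimits^\pm X_x\Bigr)=(-1)^{f(g_P)+f(g_{P'})}.
\]
The function $f$ is independent of $P$ and $P'$. It factors through the image $H$ of $\overline G$ under the affine representations $(\chi_x,\psi_x\bmod2^{j+1})$. This is a $2$-group with $\log\#H\le\exp(O(\Lambda^{0.4}))$.

We claim that $(-1)^f$ has mean zero on $H$. For $i\in V$, let $\tau_i$ belong to the prime selected by $x=0$. Let $\gamma$ be the iterated commutator of $[\tau_a,\tau_s]$ with the $j-1$ remaining $\tau_i$. If $x\ne0$, one of the $\tau_i$ acts trivially in the representation indexed by $x$, so $\psi_x(\gamma)=0$. The cocycle rule gives $\psi_0(\gamma)=\pm2^j(\omega_a-\omega_s)$. As $\chi_x(\gamma)=1$ for all $x$, we get $f(\gamma g)=f(g)+1$, which proves the claim.

Lemma \ref{lem:cheb} now gives $\E(-1)^{f(g_P)}\ll\#H\cdot nq^{-d_b/2}$. Since $d_b\ge e^{\sqrt\Lambda}$, the result follows on taking the root of order $2^{j+2}$.
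\end{proof}

\subsection{The descent}
For $j\ge1$, let $\mathcal R_j$ be the image in $\F^r$ of the module of $\omega$ with $N\omega\equiv0\pmod{2^j}$. Define $\mathcal L_j$ in the same way on the left. Both spaces have dimension $\mu_j$, the number of elementary divisors of $N$ divisible by $2^j$. They decrease with $j$ and depend only on $X\bmod2^j$.

By \eqref{eq:block}, $\mathcal R_j$ consists of right null vectors of $A_{k,\zeta}(y)$, extended by zero. Restriction to $I_k$ embeds $\mathcal L_j$ in the space of left null vectors.

\begin{lem}\label{lem:restricted}
If $j\ge\Lambda^{0.2}$, all these vectors are restricted.
\end{lem}
\begin{proof}
We may assume $k=1$. Taking the norm of $1-\alpha$ shows that $v(1-\alpha)\ll\Lambda^{0.15}$, so $v(1-\alpha)<j$.

If $N\omega\equiv0\pmod{2^j}$, then $\psi=\psi_{\alpha,\omega}$ satisfies $\psi^\Phi\equiv\alpha\psi\pmod{2^j}$ by \eqref{eq:eigen}. Since $\chi(\tau_\infty)=-1$, we have $\psi^\Phi(\tau_\infty)=\psi(\tau_\infty^q)=\psi(\tau_\infty)$. Hence $\psi(\tau_\infty)$ reduces to zero in $\F$. Its reduction is $\sum d_i\omega_i$.

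For the left side, note that $\psi_{1,\mathbf 1}=(1-\chi)/2$, and so $M(1)\mathbf 1=0$. Therefore $M(\alpha)\mathbf 1$ is $1-\alpha$ times a vector which reduces to $(d_i)_i$. Pair it with a left null vector modulo $2^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adic}]
Let $\Lambda^{0.2}\le j\le\Lambda^{0.4}$. Fix a class $\mathcal C$ of $X$ modulo $2^j$ for which $A_{k,\zeta}(y)$ is admissible and $\mu_j\ge2$. We show that $\mu_{j+1}<\mu_j$ for at least half of this class, up to a very small error.

Choose $0\ne\omega\in\mathcal R_j$ and an index $s$ as in Definition \ref{def:adm}(4). By (3) there is a huge $a$ with $\omega_a\ne\omega_s$. Since $\mu_j\ge2$, there is a non-zero element of $\mathcal L_j$ whose restriction $\eta$ to $I_k$, extended by zero, has $\eta_a=0$. By (2), $\eta_b\ne0$ for some huge $b$. Using (4), enlarge $\{a,s\}$ to a set $V$ of $j+1$ huge indices on which $\eta$ vanishes. Proposition \ref{prop:bias} now applies and provides a map $\vartheta$.

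Suppose that $X$ and $X'=X+2^jY$ lie in $\mathcal C$ and both have $\mu_{j+1}=\mu_j$. Let $N$ and $N'$ be the corresponding matrices. Then $\omega$ lifts to a right null vector of $N$ modulo $2^{j+1}$. Likewise, the chosen element of $\mathcal L_j$ lifts to a left null vector of $N'$ modulo $2^{j+1}$. Pair $2^{-j}(N'-N)$ with these two lifts. Its rows in $I_k$ are those of $Y$, and its other rows reduce to zero. We find that $\eta^{\mathsf t}Y\omega=0$ in $\F$.

Fix $X_0\in\mathcal C$. We have shown that the sign
\[
(-1)^{\vartheta(\eta^{\mathsf t}2^{-j}(X-X_0)\omega)}
\]
is constant on the part of $\mathcal C$ where $\mu_{j+1}=\mu_j$. The product of this sign with the indicator function of $\mathcal C$ is an average of functions $\Xi(X-X_0)$, with $\Xi$ as in Proposition \ref{prop:bias}. Hence
\[
\Pr(X\in\mathcal C,\ \mu_{j+1}=\mu_j)\le\tfrac12\Pr(X\in\mathcal C)+\exp(-e^{\sqrt\Lambda/2}).
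\]

Put $Z_j=2^{\mu_j}$ if $A_{k,\zeta}(y)$ is admissible and $\mu_j\ge2$, and $Z_j=0$ otherwise. There are at most $2^{\Lambda^3}$ classes $\mathcal C$. Summing over them gives $\E Z_{j+1}\le\frac34\E Z_j$, up to a negligible error. Admissibility gives $Z_j\le2^{\Lambda^{0.15}}$. For $J=\lfloor\Lambda^{0.4}\rfloor$ we obtain
\[
\E Z_J\ll2^{\Lambda^{0.15}}(3/4)^{\Lambda^{0.4}-\Lambda^{0.2}}\ll\exp(-\Lambda^{0.4}/5).
\]
By Proposition \ref{prop:corank}, a multiple eigenvalue has $\mu_J\ge2$. This proves the theorem.
\end{proof}

\section{The simplicity of the zeros}\label{sec:end}
\begin{proof}[Proof of Theorem \ref{thm:main}]
All the estimates above are uniform in the tiny factors and in degrees satisfying Lemma \ref{lem:degrees}. So we may keep conditioning on these data.

The multiple eigenvalues of $D$ are permuted by $\mathrm{Gal}(\overline\Q/\Q)$. On the event of Theorem \ref{thm:res}, each of them is therefore an algebraic integer of degree at most $\Lambda^{0.15}$. By the Riemann hypothesis for curves, its conjugates have absolute value $\sqrt q$. The coefficients of its minimal polynomial are then at most $(2\sqrt q)^{\Lambda^{0.15}}$ in absolute value. So there are only $\exp(O(\Lambda^{0.3}))$ such algebraic integers.

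Sum the bound of Theorem \ref{thm:adic} over all of them. The probability that $L(u,\chi_D)$ has a multiple zero is at most
\[
O(\Lambda^{-c})+\exp\bigl(O(\Lambda^{0.3})-\Lambda^{0.4}/5\bigr)\ll\Lambda^{-c}.
\]
This event does not depend on the markings, and the theorem follows.
\end{proof}

\end{document}
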